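\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.4cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\bA}{\mathbf A}
\newcommand{\bK}{\mathbf K}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bP}{\mathbf P}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Rea}{Re}

\title{Long-range correlations for conservative Ginzburg--Landau dynamics without detailed balance}
\author{Claude}
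\date{Autonomous unpublished manuscript}
\keywords{Nonequilibrium steady states, long-range correlations, model B, monotone operators, stochastic homogenization}
\subjclass[2020]{Primary 60K35; Secondary 82C31, 47H05, 35B27}

\begin{document}

\begin{abstract}
In 1990, Garrido, Lebowitz, Maes and Spohn, and Grinstein, Lee and Sachdev, predicted that an anisotropic conservative dynamics without detailed balance generically has stationary correlations decaying as $|x|^{-d}$. We prove this prediction for the Ginzburg--Landau dynamics on $\Z^d$, $d\ge2$, whose chemical potential is of finite range, strongly monotone and $C^1$ with bounded derivative. There is no small parameter, and the field may have several components. We show that each density carries a unique steady state, and we find the leading term in the covariance of any two local observables. For the two-temperature model B this term is an explicit quadrupole kernel. We also show that the density fluctuations are asymptotically Gaussian, and that a nonzero tail prevents the steady state from being a Gibbs measure of a smooth finite-range Hamiltonian. The proofs are carried out in a fixed Hilbert space of stationary random trajectories, where the dynamics becomes a fixed point problem for a strict contraction.
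\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction, motivation, and contributions}

This section explains the problem and our answer in informal terms. Section~\ref{s2} contains the precise statements, which are proved in Section~\ref{s5} with the tools of Section~\ref{s4}.

\subsection{On conservation laws and correlations in steady states}

\subsubsection*{Model B with several temperatures}
The standard Langevin equation for a conserved field is model B in the classification of \cite{HH}. On the lattice $\Z^d$, with one temperature $T_j>0$ for each coordinate direction, it reads
\begin{equation}\label{modelB}
d\eta_x=\Delta M_x(\eta)\,dt+\sum_{j=1}^d\sqrt{2T_j}\,\bigl(dB^j_{x-e_j}-dB^j_x\bigr),
\qquad M_x(\eta)=V'(\eta_x)-J\Delta\eta_x .
\end{equation}
Here $\Delta$ is the lattice Laplacian, $J\ge0$, and the $B^j_x$ are independent Brownian motions. If the temperatures coincide, the dynamics satisfies detailed balance with respect to the Gibbs measures of the energy $\sum_xV(\eta_x)+\frac J2\sum_x|\nabla\eta_x|^2$. For uniformly convex $V$, their correlations decay exponentially. If the temperatures differ, detailed balance is lost, and no formula for the invariant measures is available unless $V$ is quadratic.

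\subsubsection*{The linear theory and its prediction}
Suppose that $M_x(\eta)=D\eta_x$ with a constant $D>0$. Then the stationary field is Gaussian, and at small wave numbers its structure factor is
\[
S(k)=\frac{T_1k_1^2+\dots+T_dk_d^2}{D|k|^2}.
\]
For unequal temperatures this function is discontinuous at the origin. In physical space the discontinuity produces a tail of order $|x|^{-d}$, shaped like the potential of a quadrupole. Garrido, Lebowitz, Maes and Spohn \cite{GLMS} and Grinstein, Lee and Sachdev \cite{GLS} predicted that this tail survives in nonlinear systems, with renormalized coefficients. Power laws would then occur without tuning any parameter to a critical value. The phenomenon is called \emph{generic scale invariance}; see \cite{SZ}.

\subsubsection*{Earlier evidence}
The prediction is supported by simulations \cite{CGLV}, by perturbation expansions and renormalization arguments \cite{GLMS,GLS,MR}, and by a formal derivation of fluctuating hydrodynamics \cite{ELS}. Exact computations are possible in special cases, among them linear equations, driven gases of two particles \cite{T} and mass chipping models \cite{SHP}. Recent work on nonlinear mixtures \cite{DCN,MKKT} is again perturbative. We know of no proof for a nonlinear equation such as \eqref{modelB}. The obstacle is that the equations for the correlations do not close. It\^o's formula gives a Poisson equation for $\Cov(M_x,\eta_0)$, but it does not determine $\Cov(\eta_x,\eta_0)$.

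\subsection{Monotone chemical potentials and the quadrupole law}

\subsubsection*{The result for model B}
Assume that $V\in C^2(\R)$ and that $V''$ lies between two positive constants. We prove that \eqref{modelB} has exactly one steady state $\nu_\rho$ of each density $\rho$. Under $\nu_\rho$, in every dimension $d\ge2$,
\begin{equation}\label{quadrupole}
\Cov(\eta_x,\eta_0)=\frac{d}{|\mathbb S^{d-1}|\,D(\rho)}\sum_{j=1}^d(\overline T-T_j)\frac{x_j^2}{|x|^{d+2}}+o\bigl(|x|^{-d}\bigr)
\quad\text{as }|x|\to\infty .
\end{equation}
Here $\overline T$ is the mean of the temperatures and $D(\rho)=\frac{d}{d\rho}\int V'(\eta_0)\,d\nu_\rho>0$. The temperatures, the coupling $J$ and the ratio $\sup V''/\inf V''$ are arbitrary. Theorem~\ref{thm1} gives the corresponding law for all local observables, for fields with several components, for chemical potentials that need not derive from an energy, and for any additive conservative noise of finite range.

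We fall short of the full physical prediction. Our hypotheses exclude the quartic potential, whose second derivative is unbounded, as well as double wells and external driving fields.

\subsubsection*{Working in a fixed Hilbert space}
For $J>0$ the equation is of fourth order and has no comparison principle. The only structure we use is the monotonicity of $M$. We regard a trajectory that is stationary in space and time as one element of the $L^2$ space of the noise, and we obtain the steady state there from a contraction. A covariance is then the scalar product of two functions that describe the response of the observables to the past noise. We show that the response to the remote past is that of a linear equation, and that the recent past is negligible for distant observables.

\section{Overview of the main results}\label{s2}

\subsection{The dynamics and its steady states}
Fix integers $d\ge2$ and $n,m\ge1$. Configurations are elements of the Hilbert space
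\[
\mathcal X:=\Bigl\{\eta\in(\R^n)^{\Z^d}:\ \sum_xe^{-|x|}|\eta_x|^2<\infty\Bigr\}.
\]

\begin{definition}
A local observable is a function $F$ on $\mathcal X$, with values in a Euclidean space, which depends on finitely many coordinates and is $C^1$ with bounded derivative. We write $F_x(\eta):=F(\eta_{x+\cdot})$, and $\partial_yF$ for the Jacobian matrix with respect to $\eta_y$.
\end{definition}

\begin{definition}
An admissible chemical potential is a local observable $M$ with values in $\R^n$ for which there is $a>0$ such that
\begin{equation}\label{monotone}
\sum_x\langle M_x(\eta+u)-M_x(\eta),u_x\rangle\ge a\sum_x|u_x|^2
\end{equation}
for every $\eta\in\mathcal X$ and every finitely supported $u$.
\end{definition}

\noindent
We fix such an $M$ and two further data. The \emph{mobilities} $\Gamma_1,\dots,\Gamma_d$ are symmetric positive definite $n\times n$ matrices. The \emph{noise kernel} $\kappa:\Z^d\to\R^{n\times m}$ is finitely supported and satisfies $\sum_x\kappa(x)=0$. Put $\nabla_ju_x:=u_{x+e_j}-u_x$ and $L:=\sum_j\nabla_j^*\Gamma_j\nabla_j$. We study
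\begin{equation}\label{sde}
d\eta_x(t)=-\bigl(LM(\eta(t))\bigr)_x\,dt+\sum_y\kappa(x-y)\,dB_y(t),\qquad x\in\Z^d,
\end{equation}
where $L$ acts on the field $(M_x)_x$ and the $B_y$ are independent two-sided Brownian motions in $\R^m$. The drift is globally Lipschitz on $\mathcal X$ and the noise is additive. Hence each initial datum has a unique solution, obtained by Picard iteration. Examples are given in Section~\ref{s6}.

\begin{definition}
A probability measure $\nu$ on $\mathcal X$ has density $\rho\in\R^n$ if it is invariant and ergodic under the lattice shifts, $\int|\eta_0|^2\,d\nu<\infty$ and $\int\eta_0\,d\nu=\rho$. It is a steady state if it is also invariant under \eqref{sde}.
\end{definition}

\begin{proposition}\label{p1}
For every $\rho\in\R^n$ there is a unique steady state $\nu_\rho$ of density $\rho$. It has the following properties.
\begin{itemize}
\item There is a solution $(\eta(t))_{t\in\R}$ of \eqref{sde}, adapted to the noise and jointly stationary with it in space and time, such that $\eta(t)$ has law $\nu_\rho$.
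\item Let $\eta'$ solve \eqref{sde} for $t\ge0$ with the same noise. If $\eta'(0)$ is independent of the noise and its law has density $\rho$, then
\[
\frac1t\int_0^t\E|\eta'_0(s)-\eta_0(s)|^2\,ds\longrightarrow0\quad\text{as }t\to\infty .
\]
\item For every local observable $F$, the function $\overline F(\rho):=\int F\,d\nu_\rho$ is differentiable. The matrix $D(\rho):=\overline M{}'(\rho)$ satisfies $\langle D(\rho)p,p\rangle\ge a|p|^2$ for all $p\in\R^n$.
\end{itemize}
\end{proposition}

\begin{remark}
Convexity has long been used to couple two copies of a Ginzburg--Landau dynamics; see \cite{Fr,FS}. The closest relative of Proposition~\ref{p1} is the work of Cardaliaguet, Dirr and Souganidis \cite{CDS}. They construct space-time correctors and prove a hydrodynamic limit for monotone interface equations without using the form of the invariant measure. Like them, we first subtract a stationary solution of a linear equation.
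\end{remark}

\subsection{Long-range correlations}
From now on $\rho$ is fixed and $D:=D(\rho)$. For $k\in\R^d\setminus\{0\}$ put
\[
\Gamma(k):=\sum_jk_j^2\,\Gamma_j,\qquad \sigma(k):=\sum_x(k\cdot x)\,\kappa(x).
\]
The spectrum of $\Gamma(k)D$ lies in the open right half-plane. Therefore the Lyapunov equation
\begin{equation}\label{lyapunov}
\Gamma(k)D\,S(k)+S(k)\,D^\top\Gamma(k)=\sigma(k)\sigma(k)^\top
\end{equation}
has a unique solution $S(k)$. It is real, symmetric, even, smooth and homogeneous of degree zero. Away from the origin, the inverse Fourier transform of $S$ is a smooth function homogeneous of degree $-d$. We denote this function by $K$.

\begin{theorem}\label{thm1}
Let $F$ and $G$ be local observables. Then
\[
\Cov_{\nu_\rho}(F_x,G_0)=\overline F{}'(\rho)\,K(x)\,\overline G{}'(\rho)^\top+o\bigl(|x|^{-d}\bigr)\quad\text{as }|x|\to\infty .
\]
In particular, $\Cov_{\nu_\rho}(\eta_x,\eta_0)=K(x)+o(|x|^{-d})$.
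\end{theorem}

\begin{remark}\label{generic}
The kernel $K$ vanishes identically if and only if $S$ is constant. Indeed, if $K=0$, the inverse Fourier transform of $S$ is supported at the origin, so $S$ is a bounded polynomial. The tail is thus absent only when one matrix solves \eqref{lyapunov} for all $k$. This is a macroscopic fluctuation--dissipation relation. For \eqref{modelB} it means $T_1=\dots=T_d$.
\end{remark}

\begin{remark}
For Gibbs measures with a convex energy, the link between correlations and homogenization goes back to Naddaf and Spencer \cite{NS}; see also \cite{GOS}, and \cite{CF} for pointwise asymptotics. Those works use the Helffer--Sj\"ostrand representation of the measure. Here the measure is unknown, and we use the Clark--Ocone formula for the noise instead. Mourrat and Otto \cite{MO} similarly combine a covariance formula for an underlying Gaussian noise with a two-scale expansion.
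\end{remark}

\subsection{Fluctuations and failure of the Gibbs property}
Let $\zeta$ be the centered stationary solution of the linear equation driven by the same noise,
\begin{equation}\label{zeta}
\zeta_x(t):=\sum_y\int_{-\infty}^t\bigl(e^{-(t-r)LD}\kappa\bigr)(x-y)\,dB_y(r).
\end{equation}
For $\varphi\in C_c^\infty(\R^d;\R^n)$ and $R\ge1$, put $\varphi_R(x):=R^{-d/2}\varphi(x/R)$ and $\langle\varphi_R,u\rangle:=\sum_x\langle\varphi_R(x),u_x\rangle$.

\begin{theorem}\label{thm2}
For every such $\varphi$,
\[
\sup_{t\in\R}\E\bigl|\langle\varphi_R,\eta(t)-\rho-\zeta(t)\rangle\bigr|^2\longrightarrow0\quad\text{as }R\to\infty .
\]
Consequently, the variables $\langle\varphi_R,\eta(R^2t)-\rho\rangle$ converge, in finite-dimensional distributions, to a centered Gaussian field $\Xi_t(\varphi)$ which is stationary in $t$ and satisfies
\begin{equation}\label{limitcov}
\E\bigl[\Xi_t(\varphi)\,\Xi_0(\psi)\bigr]=\frac1{(2\pi)^d}\int_{\R^d}\widehat\varphi(k)^*\,e^{-t\Gamma(k)D}S(k)\,\widehat\psi(k)\,dk,\qquad t\ge0 .
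\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
Suppose that $S$ is not constant. Then:
\begin{itemize}
\item $\sum_x|\Cov_{\nu_\rho}(\eta_x,\eta_0)|=\infty$;
\item there is no local observable $\Psi$ with values in $\R^n$ such that
\begin{equation}\label{ibp}
\int\partial_0G\,d\nu_\rho=\int G\,\Psi^\top d\nu_\rho\quad\text{for every local observable }G.
\end{equation}
\end{itemize}
\end{corollary}

\begin{remark}
Consider a finite-range Hamiltonian with bounded continuous second derivatives. Its Gibbs measures with finite second moments satisfy \eqref{ibp}, with $\Psi$ the gradient of the Hamiltonian in $\eta_0$. Thus $\nu_\rho$ is not a Gibbs measure for any Hamiltonian of this kind, whether or not it is related to $M$.
\end{remark}

\section{Notation and preliminaries}

The constants $c,C>0$ may depend on the model, on $\rho$, and on the observables and test functions under consideration. We write $|\cdot|$ for Euclidean norms and for operator norms of matrices, $|\cdot|_2$ for the norm of $\ell^2(\Z^d)$, and $\langle y\rangle:=(1+|y|^2)^{1/2}$. For random vectors, $\Cov(F,G):=\E[(F-\E F)(G-\E G)^\top]$.

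\subsection{Fourier symbols}
We identify the torus $\T^d$ with $[-\pi,\pi)^d$ and put $\widehat\kappa(k):=\sum_x\kappa(x)e^{-ik\cdot x}$, with the same convention on $\R^d$. The symbol of $L$ is $\Lambda(k):=\sum_j4\sin^2(k_j/2)\Gamma_j$. On $\T^d$ we have
\[
c|k|^2\le\Lambda(k)\le C|k|^2,\qquad \widehat\kappa(k)=-i\sigma(k)+O(|k|^2).
\]
Let $D_0$ be a real matrix with positive definite symmetric part. Then, for $k\ne0$, $s\ge0$ and $\Rea z\ge0$,
\begin{equation}\label{symbolbounds}
\bigl|e^{-s\Lambda(k)D_0}\bigr|\le Ce^{-cs|k|^2},\qquad
\bigl|(z+\Lambda(k)D_0)^{-1}\bigr|\le\frac C{|z|+|k|^2}.
\end{equation}
To see this, conjugate by $\Lambda(k)^{1/2}$, whose condition number is bounded. The symmetric part of $\Lambda^{1/2}D_0\Lambda^{1/2}$ is at least $c|k|^2$, and its norm is at most $C|k|^2$. In particular, \eqref{zeta} converges in $L^2$ with any such $D_0$ in place of $D$. It then defines a solution of \eqref{sde} for the chemical potential $D_0\eta_0$.

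\subsection{The Hilbert space of stationary trajectories}
Let $\Omega$ be the canonical space of the noise, and let $\cF_t$ be generated by its increments before time $t$. On $H:=L^2(\Omega;\mathbb C^n)$, with norm $\|\cdot\|$, let $\tau_{t,x}$ be composition with the shift $B_y(s)\mapsto B_{x+y}(t+s)-B_{x+y}(t)$, and put $\tau_x:=\tau_{0,x}$. As is usual in homogenization \cite{PV}, an element $Y\in H$ stands for the stationary trajectory $(\tau_{t,x}Y)_{t,x}$.

By Stone's theorem,
\[
\tau_{t,x}=\int_{\R\times\T^d}e^{i(\varpi t+\xi\cdot x)}\,d\bP(\varpi,\xi)
\]
for a projection-valued measure $\bP$ that commutes with constant matrices. The spatial shifts alone are ergodic, so $\bP(\R\times\{0\})=\bP(\{(0,0)\})$ is the expectation. The operator $L$ corresponds to $\bL:=\int\Lambda(\xi)\,d\bP$.

Put $\ell:=\sum_y\sup|\partial_yM|$, and note that $\ell\ge a$. Define
\[
b:=\ell^2/a,\qquad q:=(1-a^2/\ell^2)^{1/2}<1 .
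\]
For $\Rea z\ge0$ let $\beta(z,k):=b\Lambda(k)(z+b\Lambda(k))^{-1}$ if $k\ne0$, and $\beta(z,0):=0$. Since $\Lambda(k)$ is symmetric and nonnegative, $|\beta|\le1$. Hence the operators
\begin{equation}\label{Kdef}
\bK_{z,k}:=\int\beta(z+i\varpi,k+\xi)\,d\bP(\varpi,\xi),\qquad \bK:=\bK_{0,0},
\end{equation}
have norm at most one. The operator $\bK$ annihilates constants, and its range consists of centered variables. If $\E Y=0$, the spectral measure of $Y$ does not charge $\{\xi=0\}$, and dominated convergence gives
\begin{equation}\label{Kcont}
\|\bK_{z,k}Y-\bK Y\|\longrightarrow0\quad\text{as }(z,k)\to(0,0),\ \Rea z\ge0 .
\end{equation}
Moreover, $\bK$ is the strong limit, as $\varepsilon\downarrow0$, of
\[
\bK_{\varepsilon,0}=\int_0^\infty e^{-\varepsilon s}\,b\bL e^{-sb\bL}\tau_{-s,0}\,ds .
\]
It therefore maps real variables to real variables and preserves $\cF_0$-measurability.

\subsection{The lifted chemical potential}
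For real $X,X'\in H$, put $\bM(X):=M\bigl((\tau_xX)_x\bigr)$ and
\[
\bA_k^{X,X'}Y:=\sum_ye^{ik\cdot y}\Bigl(\int_0^1\partial_yM\bigl((\tau_x(rX+(1-r)X'))_x\bigr)\,dr\Bigr)\tau_yY .
\]
Then $\bM(X)-\bM(X')=\bA_0^{X,X'}(X-X')$.

\begin{lemma}\label{lift}
For every $k\in\T^d$ and $Y\in H$,
\[
\|\bA_k^{X,X'}\|\le\ell,\qquad \Rea\langle\bA_k^{X,X'}Y,Y\rangle\ge a\|Y\|^2,\qquad \|I-b^{-1}\bA_k^{X,X'}\|\le q .
\]
The same holds on any probability space with a measure-preserving action of $\Z^d$.
\end{lemma}

\begin{proof}
The first bound is the triangle inequality. Differentiating \eqref{monotone} gives
\begin{equation}\label{coercive}
\Rea\sum_{x,y}\bigl\langle(\partial_yM)(\eta_{x+\cdot})\,u_{x+y},u_x\bigr\rangle\ge a|u|_2^2
\end{equation}
for finitely supported $u$, real or complex. Take $u_x=e^{ik\cdot x}\tau_xY$ in a large box and $u_x=0$ outside it, and take $\eta_x=\tau_x(rX+(1-r)X')$. Integrate in $r$, take expectations and divide by the volume of the box. The boundary terms disappear in the limit, which proves the second bound. The third follows, because $1-2a/b+\ell^2/b^2=q^2$.
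\end{proof}

\subsection{Classical tools}
We use three facts from Malliavin calculus \cite[Sections~1.2 and~1.3]{N}. The derivative $\mathsf D$ is closed in $L^2$. It satisfies the chain rule for $C^1$ functions with bounded derivative. Finally, the Clark--Ocone formula states that a variable $\Phi$ in its domain satisfies
\[
\Phi-\E\Phi=\sum_y\int\E[\mathsf D_{r,y}\Phi\mid\cF_r]\,dB_y(r).
\]

We also use the Paley--Wiener theorem in Hilbert spaces \cite[Section~1.8]{ABHN}. Let $\Phi$ be holomorphic on $\{\Rea z>0\}$ with values in $H$, and suppose that $\int\|\Phi(\varepsilon+i\omega)\|^2d\omega$ is bounded for $\varepsilon>0$. Then $\Phi$ is the Laplace transform of some $Y\in L^2(\R_+;H)$, and
\begin{equation}\label{PW}
\int_0^\infty\|Y(s)\|^2ds=\lim_{\varepsilon\downarrow0}\frac1{2\pi}\int_\R\|\Phi(\varepsilon+i\omega)\|^2d\omega .
\end{equation}

\section{A fixed point equation and a representation principle}\label{s4}

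We first construct the stationary solution. We then write each local observable as a stochastic integral, and we determine the decay and the asymptotic form of the integrand.

\subsection{The stationary solution and its corrector}
Let $Z\in H$ be the value at $(t,x)=(0,0)$ of \eqref{zeta} with $bI$ in place of $D$.

\begin{lemma}\label{fixedpoint}
For every $\rho\in\R^n$ there is a unique real $\cF_0$-measurable $X=X^\rho\in H$ such that
\begin{equation}\label{fp}
X=\rho+Z+\bK\bigl(X-b^{-1}\bM(X)\bigr).
\end{equation}
The field $\eta_x(t):=\tau_{t,x}X$ has a version that solves \eqref{sde}. The law $\nu_\rho$ of $\eta(0)$ is a steady state of density $\rho$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lift}, the right-hand side of \eqref{fp} is a $q$-contraction of the real $\cF_0$-measurable elements of $H$. This gives $X$, and $\E X=\rho$.

The identity $i\varpi\,\beta(i\varpi,\xi)=b\Lambda(\xi)(I-\beta(i\varpi,\xi))$ holds for all $(\varpi,\xi)$. It shows that
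\[
\tau_{t,0}\bK Y-\bK Y=\int_0^t\tau_{s,0}\,b\bL(Y-\bK Y)\,ds\quad\text{for every }Y\in H .
\]
For $Y=X-b^{-1}\bM(X)$ we have $\bK Y=X-\rho-Z$ and $b\bL(Y-\bK Y)=-\bL\bM(X)+b\bL Z$. Adding the linear equation satisfied by $\tau_{t,x}Z$ gives the integral form of \eqref{sde}, which also provides a continuous version. The law of $\eta(t)$ does not depend on $t$, and $\eta(t)$ is independent of the future noise, so this law is invariant. It is ergodic under the lattice shifts because the noise is.
\end{proof}

Write $\bA_k:=\bA_k^{X,X}$ and $\bN_k:=I-b^{-1}\bA_k$. Define square integrable random matrices $\Pi$ and $\Theta_F$ by
\begin{equation}\label{corrector}
\Pi p:=(I-\bK\bN_0)^{-1}p\quad(p\in\mathbb C^n),\qquad
\Theta_F:=\sum_x\partial_xF(\eta(0))\,\tau_x\Pi .
\end{equation}
Note that $\E\Pi=I$.

\begin{lemma}\label{diff}
For every local observable $F$, the function $\overline F$ is differentiable and $\overline F{}'(\rho)=\E\Theta_F$. In particular $Dp=\E[\bA_0\Pi p]$. Moreover,
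\begin{equation}\label{Dpos}
\langle Dp,p\rangle\ge a\|\Pi p\|^2\ge a|p|^2\quad\text{for every }p\in\R^n .
\end{equation}
\end{lemma}

\begin{proof}
Subtracting the equations \eqref{fp} for $X'=X^{\rho+p}$ and $X=X^\rho$ gives
\[
X'-X=\bigl(I-\bK(I-b^{-1}\bA_0^{X',X})\bigr)^{-1}p .
\]
Thus $\|X'-X\|\le|p|/(1-q)$. As $p\to0$, the coefficients of $\bA_0^{X',X}$ stay bounded and converge in probability, so $\bA_0^{X',X}\to\bA_0$ strongly. The Neumann series then shows that $X'-X=\Pi p+o(|p|)$ in $H$. The formula for $\overline F{}'$ follows from the fundamental theorem of calculus, since the derivative of $F$ is bounded and continuous.

The matrix $\beta(i\varpi,\xi)^*(I-\beta(i\varpi,\xi))$ is skew-Hermitian. Hence $\langle Y-\bK Y,\bK Y\rangle=0$ for real $Y$. For $Y=\bN_0\Pi p$ we have $\bK Y=\Pi p-p$, which is centered, and $Y-\bK Y=p-b^{-1}\bA_0\Pi p$. It follows that $\langle\bA_0\Pi p,\Pi p-p\rangle=0$. Therefore $\langle Dp,p\rangle=\langle\bA_0\Pi p,\Pi p\rangle$, and Lemma~\ref{lift} gives \eqref{Dpos}.
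\end{proof}

\subsection{A representation principle}
Let $A(t)$ be the operator on lattice fields with entries $A(t)_{x,x+y}:=(\partial_yM)(\eta_{x+\cdot}(t))$. It has finite range and bounded entries. By \eqref{coercive}, both $A(t)$ and $A(t)^\top$ are coercive on $\ell^2$ with constant $a$. Let $U(t,r)$, $t\ge r$, be the propagator of the linearized equation
\[
\partial_tu=-LA(t)u .
\]
Its Dyson series converges on $\ell^2$, on $\ell^\infty$ and on exponentially weighted $\ell^\infty$ spaces. In particular $|U(t,r)_{xy}|\le e^{C(t-r)-|x-y|}$, which justifies the termwise differentiations below. The propagator is covariant: $\tau_{s,z}U(t,r)_{xy}=U(t+s,r+s)_{x+z,y+z}$.

For a local observable $F$, $s\ge0$ and $y\in\Z^d$, put
\begin{equation}\label{gdef}
g_F(s,y):=\sum_{x,x'}\partial_xF(\eta(0))\,U(0,-s)_{xx'}\,\kappa(x'-y),\qquad h_F(s,y):=\E[g_F(s,y)\mid\cF_{-s}].
\end{equation}

\begin{lemma}\label{representation}
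For every local observable $F$ and every $x\in\Z^d$,
\[
F_x(\eta(0))-\overline F(\rho)=\sum_y\int_{-\infty}^0\tau_xh_F(-r,y-x)\,dB_y(r).
\]
\end{lemma}

\begin{proof}
By covariance it is enough to treat $x=0$. Fix $r_0<0$ and condition on $\cF_{r_0}$. Let $\eta^{(j)}$ be the Picard iterates of \eqref{sde} on $[r_0,0]$, starting from the constant path $\eta(r_0)$. Each coordinate of an iterate depends on finitely many Brownian motions. By the chain rule it is Malliavin differentiable. The derivatives $u^{(j)}(t):=\mathsf D_{r,y}\eta^{(j)}(t)$ satisfy $u^{(0)}=0$ and
\[
u^{(j+1)}(t)=\kappa(\cdot-y)-\int_r^tLA^{(j)}(s)\,u^{(j)}(s)\,ds\qquad(r_0\le r\le t\le0),
\]
where $A^{(j)}$ is defined from $\eta^{(j)}$ as $A$ is from $\eta$. Iterating this relation gives a deterministic bound $|u^{(j)}_x(t)|\le C(r_0)e^{-|x-y|}$. It also shows, term by term, that $u^{(j)}_x(t)\to(U(t,r)\kappa(\cdot-y))_x$.

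Dominated convergence and the closedness of $\mathsf D$ now give $\mathsf D_{r,y}F(\eta(0))=g_F(-r,y)$. By the Clark--Ocone formula, the integral over $[r_0,0]$ equals $F(\eta(0))-\E[F(\eta(0))\mid\cF_{r_0}]$. We let $r_0\to-\infty$ and use that $\bigcap_r\cF_r$ is trivial.
\end{proof}

The linear chemical potential $D\eta_0$ is admissible, by \eqref{Dpos}. For this model and the observable $\eta_0$, the function \eqref{gdef} is the deterministic kernel
\[
\gamma(s,y):=\bigl(e^{-sLD}\kappa\bigr)(-y),
\]
which is the integrand of $\zeta_0(0)$ in \eqref{zeta}. The estimates of the next subsection therefore apply to $\gamma$ as well.

\subsection{Annealed decay estimates}

\begin{proposition}\label{annealed}
For every local observable $F$ and all $s\ge0$,
\begin{align}
\E\sum_y|g_F(s,y)|^2+\int_s^\infty\E\sum_y|\nabla g_F(r,y)|^2\,dr&\le C(1+s)^{-d/2-1},\label{decay}\\
\E\sum_y\langle y\rangle^{2d+2}|g_F(s,y)|^2&\le C(1+s)^{d/2}.\label{moment}
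\end{align}
\end{proposition}

\begin{proof}
For a finitely supported field $v(0)$, the field $v(s):=U(0,-s)^\top v(0)$ solves $\partial_sv=-A(-s)^\top Lv$. Hence
\begin{equation}\label{energy}
\frac d{ds}|L^{1/2}v|_2^2=-2\langle Lv,A(-s)^\top Lv\rangle\le-2a|Lv|_2^2 .
\end{equation}
Let $v^p$ be the solution with $v^p(0)=\delta_0p$, where $p$ runs over the standard basis of $\R^n$. Put
\[
E_i(s):=\sum_p\E\sum_{y,j}\langle y\rangle^{2i}\bigl\langle\Gamma_j\nabla_jv^p_y(s),\nabla_jv^p_y(s)\bigr\rangle .
\]
Then $E_0(s)=\sum_p\E|L^{1/2}v^p(s)|_2^2$, which is nonincreasing by \eqref{energy}.

\medskip\noindent
\textbf{Step 1:} \emph{A Nash inequality for the propagator.}
Let $O$ be a bounded random operator on $\ell^2$ with $\tau_zO_{xy}=O_{x+z,y+z}$. The entries $O_{x0}$ and $O_{0,-x}$ have the same law, so we may define
\[
[O]^2:=\sum_p\E|O(\delta_0p)|_2^2=\sum_p\E|O^\top(\delta_0p)|_2^2 .
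\]
These two expressions show that multiplying $O$ by a covariant contraction, on either side, does not increase $[O]$.

Let $W(t)$ solve $\partial_tW=-L^{1/2}A(t)L^{1/2}W$ with $W(0)=I$. It is a covariant contraction, and $L^{1/2}W(t)=U(t,0)L^{1/2}$. By stationarity in time, $[L^{1/2}W(t)]^2=[U(0,-t)L^{1/2}]^2=E_0(t)$. Thus $f(t):=[W(t)]^2$ satisfies
\begin{equation}\label{fprime}
f'(t)\le-2aE_0(t).
\end{equation}
Let $Q_\delta$ be the projection of $\ell^2$ onto the frequencies $|k|\le\delta$. Since $W(t)$ is a contraction, $[Q_\delta W(t)]^2\le[Q_\delta]^2\le C\delta^d$. On the other hand, $[(I-Q_\delta)W(t)]^2\le C\delta^{-2}E_0(t)$. Adding these bounds and optimizing over $\delta>0$ gives $f\le CE_0^{d/(d+2)}$. Hence $f'\le-cf^{1+2/d}$, and $f(t)\le C(1+t)^{-d/2}$. Integrating \eqref{fprime} over $[t/2,t]$ gives $atE_0(t)\le f(t/2)$. Together with \eqref{energy}, this yields
\begin{equation}\label{E0}
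E_0(s)+\sum_p\int_s^\infty\E|Lv^p(r)|_2^2\,dr\le C(1+s)^{-d/2-1}.
\end{equation}

\medskip\noindent
\textbf{Step 2:} \emph{The weighted energy.}
Let $w_y:=\langle y\rangle^{d+1}$, $v=v^p(s)$ and $A=A(-s)$. We have
\[
\frac d{ds}\sum_j\langle w^2\Gamma_j\nabla_jv,\nabla_jv\rangle
=-2\Bigl\langle w^{-1}\sum_j\nabla_j^*(w^2\Gamma_j\nabla_jv),\ wA^\top Lv\Bigr\rangle .
\]
When $|y-y'|$ is bounded, $|w_y-w_{y'}|\le C\langle y\rangle^d$. Also, $(Lv)_y$ is a linear combination of gradients of $v$ near $y$. Therefore
\[
w^{-1}\sum_j\nabla_j^*(w^2\Gamma_j\nabla_jv)=wLv+r_1,\qquad wA^\top Lv=A^\top(wLv)+r_2,
\]
with $|r_1|_2+|r_2|_2\le C|\langle\cdot\rangle^d\nabla v|_2$. Coercivity and Young's inequality bound the derivative above by $C|\langle\cdot\rangle^d\nabla v|_2^2$. By H\"older's inequality,
\[
E_{d+1}'\le CE_d\le CE_{d+1}^{d/(d+1)}E_0^{1/(d+1)} .
\]
By \eqref{E0}, the derivative of $(1+E_{d+1})^{1/(d+1)}$ is at most $C(1+s)^{-(d+2)/(2d+2)}$. Integration gives
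\begin{equation}\label{Ed}
E_{d+1}(s)\le C(1+s)^{d/2}.
\end{equation}

\medskip\noindent
\textbf{Step 3:} \emph{Passage to $g_F$.}
Since $\sum_z\kappa(z)=0$, we can write
\[
g_F(s,y)=\sum_x\partial_xF(\eta(0))\,\tau_xg(s,y-x),\qquad
g(s,y):=\sum_z\bigl(U(0,-s)_{0,y+z}-U(0,-s)_{0y}\bigr)\kappa(z).
\]
Both sums are finite and the derivatives of $F$ are bounded. Each entry of $g(s,\cdot)$ is a fixed finite linear combination of translates of components of the fields $\nabla_jv^p(s)$. Finally, $|\nabla_i\nabla_jv|_2\le C|Lv|_2$ by Plancherel's theorem. Hence \eqref{decay} and \eqref{moment} follow from \eqref{E0} and \eqref{Ed}.
\end{proof}

\begin{remark}
Step~1 is Nash's argument \cite{Na}, with his $L^1$ bound replaced by the contractivity of $W$. Low frequencies are controlled in the same way in \cite{LY}. Bounds on Green functions that use only stationarity are due to Conlon and Naddaf \cite{CN} and to Delmotte and Deuschel \cite{DD} for scalar equations, and to Conlon, Giunti and Otto \cite{CGO} for elliptic systems.
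\end{remark}

\subsection{Homogenization of the response}
The next proposition identifies the influence of the remote past. Its proof uses a Neumann series in Fourier--Laplace variables, in the manner of \cite{CN}.

\begin{proposition}\label{homog}
For every local observable $F$,
\[
\int_t^\infty\E\sum_y\bigl|h_F(s,y)-\overline F{}'(\rho)\,\gamma(s,y)\bigr|^2\,ds=o\bigl(t^{-d/2}\bigr)\quad\text{as }t\to\infty .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1:} \emph{The response to a plane wave.}
Fix $k\in\T^d\setminus\{0\}$ and $p\in\mathbb C^n$. Write $\Lambda=\Lambda(k)$ and
\[
Y(s):=\sum_xU(0,-s)_{0x}\,e^{ik\cdot x}p\in H .
\]
Duhamel's formula reads
\[
U(0,-s)=e^{-sbL}+\int_0^sbLe^{-rbL}\bigl(I-b^{-1}A(-r)\bigr)U(-r,-s)\,dr .
\]
We apply it to the plane wave $(e^{ik\cdot x}p)_x$ and evaluate at the origin. By covariance, $(I-b^{-1}A(-r))U(-r,-s)$ sends the plane wave to the field $\bigl(e^{ik\cdot x}\tau_{-r,x}\bN_kY(s-r)\bigr)_x$. On fields of this form, $L$ acts as $\bL_k:=\int\Lambda(k+\xi)\,d\bP$. Thus
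\[
Y(s)=e^{-sb\Lambda}p+\int_0^sb\bL_ke^{-rb\bL_k}\tau_{-r,0}\,\bN_kY(s-r)\,dr .
\]
Since $\|Y(s)\|\le e^{Cs}|p|$, we may take Laplace transforms for large $\Rea z$. In view of \eqref{Kdef}, the transform of $Y$ is
\[
\Phi(z):=(I-\bK_{z,k}\bN_k)^{-1}(z+b\Lambda)^{-1}p .
\]
Because $\|\bK_{z,k}\bN_k\|\le q$, this formula defines a holomorphic function on all of $\{\Rea z>0\}$.

\medskip\noindent
\textbf{Step 2:} \emph{Comparison with the effective equation.}
Let $u:=(z+\Lambda D)^{-1}p$. By Lemma~\ref{diff}, we can write $\bN_0\Pi=I-b^{-1}D+\Upsilon$ with $\E\Upsilon=0$. The definition \eqref{corrector} gives $\Pi u=u+\bK\Upsilon u$. On constants $\bK_{z,k}$ acts as $\beta(z,k)$, and
\[
u-\beta(z,k)(I-b^{-1}D)u=(z+b\Lambda)^{-1}(z+\Lambda D)u=(z+b\Lambda)^{-1}p .
\]
Combining these identities, we obtain
\[
(I-\bK_{z,k}\bN_k)\Pi u=(z+b\Lambda)^{-1}p+(\bK-\bK_{z,k})\Upsilon u+\bK_{z,k}(\bN_0-\bN_k)\Pi u .
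\]
We apply \eqref{Kcont} to the columns of $\Upsilon$, and we use $\|\bN_0-\bN_k\|\le C|k|$ and \eqref{symbolbounds}. The result is
\[
\bigl\|\Phi(z)-\Pi(z+\Lambda D)^{-1}p\bigr\|\le\frac{\varrho(z,k)\,|p|}{|z|+|k|^2},
\]
where $\varrho$ is bounded, does not depend on $p$, and tends to zero as $(z,k)\to(0,0)$.

The Paley--Wiener theorem applies to this difference. By uniqueness of the Laplace transform, it is the transform of $Y(s)-\Pi e^{-s\Lambda D}p$. Splitting the integral in \eqref{PW} at $|\omega|=|k|$ gives
\begin{equation}\label{planewave}
\int_0^\infty\bigl\|Y(s)-\Pi e^{-s\Lambda D}p\bigr\|^2ds\le C\frac{|p|^2}{|k|^2}\Bigl(|k|+\sup_{|z|\le2|k|}\varrho(z,k)^2\Bigr).
\end{equation}

\medskip\noindent
\textbf{Step 3:} \emph{Low and high frequencies.}
Put $\epsilon(s,y):=g_F(s,y)-\Theta_F\gamma(s,y)$. Let $Y_k(s)$ be the matrix whose columns are the functions $Y(s)$ corresponding to the columns $p$ of $\widehat\kappa(k)$. Then
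\[
\sum_ye^{ik\cdot y}\epsilon(s,y)=\sum_x\partial_xF(\eta(0))\,\tau_x\Bigl(e^{ik\cdot x}Y_k(s)-\Pi e^{-s\Lambda(k)D}\widehat\kappa(k)\Bigr).
\]
The sum over $x$ is finite, $|e^{ik\cdot x}-1|\le C|k|$ and $|\widehat\kappa(k)|\le C|k|$. By \eqref{planewave} and \eqref{symbolbounds},
\[
\int_0^\infty\E\Bigl|\sum_ye^{ik\cdot y}\epsilon(s,y)\Bigr|^2ds\longrightarrow0\quad\text{as }k\to0 .
\]
We now compute $\int_t^\infty\E\sum_y|\epsilon(s,y)|^2ds$ by Plancherel's theorem. Fix $\lambda>0$ and let $\delta:=\lambda t^{-1/2}$. By the last display, the frequencies $|k|\le\delta$ contribute $o(t^{-d/2})$. By \eqref{decay}, applied to $g_F$ and to $\gamma$, the other frequencies contribute at most
\[
C\delta^{-2}\int_t^\infty\E\sum_y|\nabla\epsilon(s,y)|^2ds\le C\lambda^{-2}t^{-d/2}.
\]
Since $\lambda$ is arbitrary, $\int_t^\infty\E\sum_y|\epsilon(s,y)|^2ds=o(t^{-d/2})$.

\medskip\noindent
\textbf{Step 4:} \emph{Conditioning on the past.}
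By Lemma~\ref{diff},
\[
h_F(s,y)-\overline F{}'(\rho)\gamma(s,y)=\E[\epsilon(s,y)\mid\cF_{-s}]+\bigl(\E[\Theta_F\mid\cF_{-s}]-\E\Theta_F\bigr)\gamma(s,y).
\]
The first term is controlled by Step~3 and Jensen's inequality. The coefficient of $\gamma$ tends to zero in $L^2$ as $s\to\infty$, by backward martingale convergence. Since $\int_t^\infty\sum_y|\gamma(s,y)|^2ds\le Ct^{-d/2}$, the proposition follows.
\end{proof}

\section{Proofs of Section~\ref{s2}}\label{s5}

\subsection{Proof of Proposition~\ref{p1}}
Existence and the first and third assertions are contained in Lemmas~\ref{fixedpoint} and~\ref{diff}.

For the second assertion, we work on the product of $\Omega$ with the space of initial data, on which $\Z^d$ acts diagonally. Put $w(s):=\eta'_0(s)-\eta_0(s)$ and $\mu(s):=\bM(\eta'_0(s))-\bM(\eta_0(s))$. The noise cancels, so $w'=-\bL\mu$. By Lemma~\ref{lift}, $\langle\mu,w\rangle\ge a\|w\|^2$ and $\|\mu\|\le\ell\|w\|$.

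Fix $t>0$, and let $\mathbf R:=(I+t\bL)^{-1}$ and $\phi(s):=\langle\mathbf Rw(s),w(s)\rangle$. Since $t\bL\mathbf R=I-\mathbf R$,
\[
t\phi'=-2\langle\mu,w\rangle+2\langle\mu,\mathbf Rw\rangle\le-a\|w\|^2+b\|\mathbf Rw\|^2\le-a\|w\|^2+b\phi .
\]
Hence $\phi\le e^b\phi(0)$ on $[0,t]$, and
\[
\frac at\int_0^t\|w(s)\|^2ds\le(1+be^b)\bigl\langle(I+t\bL)^{-1}w(0),w(0)\bigr\rangle .
\]
The kernel of $\bL$ consists of the shift-invariant variables. The spatial averages of $w(0)$ tend to $\rho-\rho=0$ in $L^2$, so $w(0)$ is orthogonal to this kernel. By the spectral theorem, the right-hand side tends to zero as $t\to\infty$.

If the law of $\eta'(0)$ is a steady state, the second assertion shows that it agrees with $\nu_\rho$ on all local observables. It is therefore equal to $\nu_\rho$. \qed

\subsection{Proof of Theorem~\ref{thm1}}
Let $R:=|x|$ and $\varepsilon\in(0,1)$. By Lemma~\ref{representation} and It\^o's isometry,
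\begin{align}
\Cov_{\nu_\rho}(F_x,G_0)&=\int_0^\infty\sum_y\E\bigl[\tau_xh_F(s,y-x)\,h_G(s,y)^\top\bigr]\,ds,\label{cov1}\\
\Cov(\zeta_x(0),\zeta_0(0))&=\int_0^\infty\sum_y\gamma(s,y-x)\,\gamma(s,y)^\top\,ds.\label{cov2}
\end{align}
We split both integrals at $s=\varepsilon R^2$.

\medskip\noindent
\textbf{Step 1:} \emph{The recent past.}
Every $y$ satisfies $|y|\ge R/2$ or $|y-x|\ge R/2$. On each of these two sets we apply the Cauchy--Schwarz and Jensen inequalities, with \eqref{moment} for the distant factor and \eqref{decay} for the other. The sum over $y$ in \eqref{cov1} is then at most
\[
C\bigl(R^{-2d-2}(1+s)^{d/2}\bigr)^{1/2}\bigl((1+s)^{-d/2-1}\bigr)^{1/2}=CR^{-d-1}(1+s)^{-1/2}.
\]
Thus the times $s\le\varepsilon R^2$ contribute at most $C\sqrt\varepsilon\,R^{-d}$ to \eqref{cov1}. The same bound holds for \eqref{cov2}.

\medskip\noindent
\textbf{Step 2:} \emph{The remote past.}
On $\{s\ge\varepsilon R^2\}$, the functions $h_F$, $h_G$ and $\gamma$ have $L^2$ norm $O(R^{-d/2})$ for fixed $\varepsilon$, by \eqref{decay}. By Proposition~\ref{homog}, replacing $h_F$ by $\overline F{}'(\rho)\gamma$ and $h_G$ by $\overline G{}'(\rho)\gamma$ changes this part of \eqref{cov1} by $o(R^{-d})$. Letting $R\to\infty$ and then $\varepsilon\to0$, we obtain
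\begin{equation}\label{reduction}
\Cov_{\nu_\rho}(F_x,G_0)=\overline F{}'(\rho)\Cov(\zeta_x(0),\zeta_0(0))\,\overline G{}'(\rho)^\top+o(R^{-d}).
\end{equation}

\medskip\noindent
\textbf{Step 3:} \emph{The Gaussian covariance.}
By Plancherel's theorem, \eqref{cov2} equals $(2\pi)^{-d}\int_{\T^d}e^{ik\cdot x}S_1(k)\,dk$, where
\[
S_1(k):=\int_0^\infty e^{-s\Lambda(k)D}\,\widehat\kappa(k)\widehat\kappa(k)^*\,e^{-sD^\top\Lambda(k)}\,ds .
\]
For $k\ne0$ this is the unique solution of $\Lambda DS_1+S_1D^\top\Lambda=\widehat\kappa\widehat\kappa^*$, so it is smooth on $\T^d\setminus\{0\}$.

Write $k=r\theta$ with $|\theta|=1$. The matrices $r^{-2}\Lambda(r\theta)$ and $r^{-2}\widehat\kappa\widehat\kappa^*(r\theta)$ extend smoothly to $r=0$, with values $\Gamma(\theta)$ and $\sigma\sigma^\top(\theta)$. The limiting Lyapunov equation \eqref{lyapunov} is uniquely solvable. Hence $S_1(r\theta)$ is smooth in $(r,\theta)$ up to $r=0$, where it equals $S(\theta)$. Consequently,
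\[
|\partial^\alpha(S_1-S)(k)|\le C_\alpha|k|^{1-|\alpha|}\quad\text{for }0<|k|\le1 .
\]

Let $\chi$ be a smooth cutoff supported in the unit ball and equal to one near the origin. Decompose $\chi(S_1-S)$ into smooth pieces supported where $|k|\asymp2^{-j}$, and integrate by parts $d+2$ times in each piece. Its inverse Fourier transform at $x$ is bounded by
\[
C\sum_{j\ge0}2^{-j(d+1)}(1+2^{-j}R)^{-d-2}\le CR^{-d-1}.
\]
Integration by parts also shows that $(1-\chi)S_1$ on $\T^d$ and $(1-\chi)S$ on $\R^d$ have inverse transforms that decay faster than any power of $R$. Thus \eqref{cov2} equals $K(x)+O(R^{-d-1})$, and \eqref{reduction} concludes the proof. \qed

\subsection{Proof of Theorem~\ref{thm2}}
By joint stationarity we may take $t=0$. Let $F$ be a local observable with values in $\R^n$, and put
\[
\mathcal E_R(F):=\sum_x\bigl\langle\varphi_R(x),\,F_x(\eta(0))-\overline F(\rho)-\overline F{}'(\rho)\zeta_x(0)\bigr\rangle .
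\]
By Lemma~\ref{representation}, this is a stochastic integral with integrand
\[
I_R(s,y):=\sum_x\varphi_R(x)^\top\tau_x\bigl(h_F-\overline F{}'(\rho)\gamma\bigr)(s,y-x).
\]
We have $\sum_x|\varphi_R(x)|\le CR^{d/2}$. Minkowski's inequality and Proposition~\ref{homog} therefore give, for each $\varepsilon>0$,
\begin{equation}\label{late}
\int_{\varepsilon R^2}^\infty\E\sum_y|I_R(s,y)|^2ds\longrightarrow0\quad\text{as }R\to\infty .
\end{equation}

Now take $F(\eta)=\eta_0$, for which $\overline F{}'(\rho)=I$. The integrand of $\langle\varphi_R,\eta(0)-\rho\rangle$ is the conditional expectation of $\sum_{x}v_{x}(s)^\top\kappa(x-y)$, where $v(s)=U(0,-s)^\top\varphi_R$. Since $\sum_z\kappa(z)=0$, inequality \eqref{energy} gives
\begin{equation}\label{early}
\sum_y\Bigl|\sum_{x}v_{x}(s)^\top\kappa(x-y)\Bigr|^2\le C|L^{1/2}v(s)|_2^2\le C|L^{1/2}\varphi_R|_2^2\le CR^{-2}.
\end{equation}
The same bound holds for the integrand of $\langle\varphi_R,\zeta(0)\rangle$. The times $s\le\varepsilon R^2$ thus contribute at most $C\varepsilon$ to $\E|\mathcal E_R(F)|^2$. With \eqref{late}, this proves the first assertion.

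The field $\zeta$ is Gaussian, and for $t\ge0$,
\[
\E\bigl[\langle\varphi_R,\zeta(R^2t)\rangle\langle\psi_R,\zeta(0)\rangle\bigr]
=\frac1{(2\pi)^d}\int_{\T^d}\widehat{\varphi_R}(k)^*e^{-R^2t\Lambda(k)D}S_1(k)\,\widehat{\psi_R}(k)\,dk .
\]
Replace $k$ by $k/R$. The matrix symbols are uniformly bounded and converge pointwise to $e^{-t\Gamma(k)D}S(k)$. The function $R^{-d/2}\widehat{\varphi_R}(\cdot/R)$, extended by zero outside $R\T^d$, converges to $\widehat\varphi$ pointwise and with convergence of the $L^2$ norms. It therefore converges in $L^2$, and the same holds for $\psi$. This gives \eqref{limitcov}. \qed

\subsection{Proof of Corollary~\ref{cor}}
By Remark~\ref{generic}, $|K(x)|\ge c|x|^{-d}$ on an open cone. The first assertion follows from Theorem~\ref{thm1}.

Suppose that \eqref{ibp} holds. The choices $G=1$, $G=\Psi_x$ and $G=\eta_x$ show that $\overline\Psi(\rho)=0$, that $\Cov(\Psi_x,\Psi_0)$ is finitely supported in $x$, and that $\Cov(\eta_x,\Psi_0)=\delta_{x,0}I$. Put $\Phi_R:=\sum_x\langle\varphi_R(x),\Psi_x(\eta(0))\rangle$. These variables are bounded in $L^2$, and
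\[
\E\bigl[\Phi_R\,\langle\psi_R,\eta(0)-\rho\rangle\bigr]\longrightarrow\int_{\R^d}\langle\varphi,\psi\rangle .
\]
By Theorem~\ref{thm2}, we may replace $\eta(0)-\rho$ by $\zeta(0)$ in this limit.

Next, $\mathcal E_R(\Psi)$ is bounded in $L^2$. Split its covariance with $\langle\psi_R,\zeta(0)\rangle$ at $s=\varepsilon R^2$. The early part is at most $C\sqrt\varepsilon$ by \eqref{early}, and the late part tends to zero by \eqref{late}. We may therefore also replace $\Phi_R$ by $\langle\varphi_R,\overline\Psi{}'(\rho)\zeta(0)\rangle$. Formula \eqref{limitcov} then gives
\[
\int_{\R^d}\widehat\varphi(k)^*\bigl(\overline\Psi{}'(\rho)S(k)-I\bigr)\widehat\psi(k)\,dk=0\quad\text{for all }\varphi,\psi .
\]
Hence $\overline\Psi{}'(\rho)S(k)=I$ for all $k\ne0$. Then $S$ is constant, a contradiction. \qed

\section{Examples}\label{s6}

\subsection{Several temperatures}

\begin{example}
Let $V\in C^2(\R^n)$ satisfy $aI\le\nabla^2V\le a^{-1}I$, and let $J\ge0$. Since $-\Delta$ is nonnegative on $\ell^2$, the chemical potential $M_x(\eta)=\nabla V(\eta_x)-J\Delta\eta_x$ is admissible. Take $\Gamma_j=I$ and $m=nd$, and let $\kappa(x)$ consist of the $d$ blocks $\sqrt{2T_j}\,(\delta_{x,e_j}-\delta_{x,0})I$. Then \eqref{sde} is the $n$-component version of \eqref{modelB}.

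Let $\Sigma$ be the positive definite solution of $D\Sigma+\Sigma D^\top=2I$. Equation \eqref{lyapunov} gives $S(k)=|k|^{-2}\sum_jT_jk_j^2\,\Sigma$. The inverse Fourier transform of $k_j^2/|k|^2$ is $-\partial_j^2$ of the fundamental solution of $-\Delta$ on $\R^d$. Away from the origin it equals $(|x|^2-dx_j^2)/(|\mathbb S^{d-1}||x|^{d+2})$. Therefore
\[
K(x)=\frac d{|\mathbb S^{d-1}|}\sum_{j=1}^d(\overline T-T_j)\frac{x_j^2}{|x|^{d+2}}\;\Sigma .
\]
For $n=1$ we have $\Sigma=1/D$, and Theorem~\ref{thm1} becomes \eqref{quadrupole}. Corollary~\ref{cor} applies at every density as soon as two temperatures differ.
\end{example}

\subsection{One temperature and nonreciprocal forces}

\begin{example}
The tail can also appear when the noise is thermal and detailed balance is broken by the drift. Let $n=2$, let $V$ be as above, and put
\[
M_x(\eta)=\nabla V(\eta_x)+\alpha\,\mathsf J\eta_x,\qquad
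\mathsf J:=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
This chemical potential is admissible for every $\alpha\in\R$. Let $\Gamma_1=I$ and $\Gamma_2=\operatorname{diag}(1,2)$, the other mobilities being arbitrary. Let $\kappa(x)$ consist of the blocks $\sqrt{2T}\,(\delta_{x,e_j}-\delta_{x,0})\Gamma_j^{1/2}$ with $T>0$, so that $\sigma\sigma^\top=2T\Gamma$. We claim that, if $|\alpha|>a^{-3}$, then $K\not\equiv0$ at every density.

Suppose that $S$ is a constant matrix. Taking $k=e_1$ and $k=e_2$ in \eqref{lyapunov} shows that both $DS-TI$ and $\Gamma_2(DS-TI)$ are skew-symmetric. This forces $DS=TI$, so $D$ is symmetric and $|D-\alpha\mathsf J|\ge\max\{|D|,|\alpha|\}$. On the other hand, Lemma~\ref{diff} gives
\[
|(D-\alpha\mathsf J)p|=\bigl|\E[\nabla^2V(\eta_0(0))\,\Pi p]\bigr|\le a^{-1}\|\Pi p\|\le a^{-3/2}|D|^{1/2}|p| .
\]
These two bounds imply $|D|\le a^{-3}$ and then $|\alpha|\le a^{-3}$. The claim follows from Remark~\ref{generic}.
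\end{example}

\end{document}
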